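# Local list decoding up to capacity at the cost of local unique decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit high-rate locally list recoverable codes, and capacity-achieving locally list decodable codes, with constant alphabet size, constant list size and $2^{O(\sqrt{\log n\log\log n})}$ queries. This matches the best known bound for local unique decoding. Previous capacity-achieving codes needed $n^{\Omega(1)}$ queries for constant list size, and $\exp(\tilde O(\log^{3/4}n))$ queries with growing list size. More generally, any high-rate locally decodable code yields a capacity-achieving locally list decodable code with only $O(\log n\,(\log\log n)^3)$ times as many queries, even at the optimal trade-off between rate, radius and list size. The main ingredient is an elementary code of rate $1-\varepsilon$ that is approximately locally list recoverable with $O(\log n\,(\log\log n)^3)$ queries.

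## 1. Introduction

### 1.1 Definitions

Logarithms are base 2, and $\operatorname{dist}$ is relative Hamming distance. A code is an injective map $C:\Sigma^k\to\Gamma^n$. Its rate is $k\log|\Sigma|/(n\log|\Gamma|)$. For a tuple $S=(S_1,\dots,S_n)$ of subsets of $\Gamma$ of size at most $\ell$, let $\operatorname{dist}(c,S)$ be the fraction of $i$ with $c_i\notin S_i$. A query to $S$ returns one list $S_i$. List decoding is the case $\ell=1$.

- $C$ is a *locally decodable code* (LDC) of radius $\tau$ if a randomized algorithm, given $i$ and oracle access to a word within distance $\tau$ of $C(x)$, returns $x_i$ with probability at least $2/3$.
- $C$ is *$(\alpha,\ell,L)$-locally list recoverable* if a randomized preprocessing step outputs randomized algorithms $A_1,\dots,A_L$, with oracle access to $S$, such that the following holds. Whenever $\operatorname{dist}(C(x),S)\le\alpha$, with probability at least $2/3$ some $A_a$ satisfies $\Pr[A_a(i)=x_i]\ge 2/3$ for every $i$.
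- An *$(\alpha,\ell,L,\eta)$-approximate decoder* for $C$ takes a random seed $\omega$, an index $a\in[L]$ and a position $i\in[k]$. It queries $S$ and deterministically outputs a symbol $x^{\omega,a}_i$. Whenever $\operatorname{dist}(C(x),S)\le\alpha$, we require
$$\mathbb E_\omega\min_{a\in[L]}\operatorname{dist}(x^{\omega,a},x)\le\eta .$$

We call $\alpha$ the radius and $\eta$ the accuracy. Queries are counted per output symbol. Running times include generating the seed, and algorithms may draw uniform integers from a given range.

### 1.2 Previous work

Hemenway, Ron-Zewi and Wootters [HRW17] gave the first high-rate locally list recoverable codes. From them they obtained the first locally list decodable codes that achieve capacity, meaning rate $R$ and radius $1-R-\varepsilon$. To our knowledge, the best results over constant alphabets are as follows. Here $\beta>0$ is any constant and $Q^*(n)=2^{O(\sqrt{\log n\log\log n})}$.

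| Source | Rate and radius | Queries | List size |
|---|---|---|---|
| [HRW17] | capacity | $n^\beta$ | $\exp\exp\exp(\log^* n)$; $O(1)$ non-explicitly |
| Kopparty, Ron-Zewi, Saraf, Wootters [KRSW18] | capacity | $n^\beta$ | $O(1)$ |
| [KRSW18] | capacity | $2^{O((\log n)^{3/4}(\log\log n)^{1/4})}$ | $Q^*(n)$ |
| Dikstein, Hopkins, Impagliazzo, Pitassi [DHIP26] | binary, rate $2^{-O(1/\varepsilon^3)}$, radius $\frac12-\varepsilon$ | $Q^*(n)$ | $\tilde O(1/\varepsilon^2)$ |
| **This paper** | **capacity** | $Q^*(n)$ | $O(1/\varepsilon)$ |

The bound $Q^*(n)$ is the best known even for constant-rate LDCs over a constant alphabet, and is due to Kopparty, Meir, Ron-Zewi and Saraf [KMRS17]. Polylogarithmic query complexity is known when symbols have $k^{\beta}$ bits [Yan25].

For approximate decoding, the high-rate tensor codes of [HRW17] use $k^\beta$ queries; see [FRW26] for a recent deterministic version. The codes of [DHIP26] reach radius $\frac12-\varepsilon$ with $(\log k)^{\exp(O(1/\varepsilon^3))}$ queries, list size $\tilde O(1/\varepsilon^2)$ and rate $2^{-O(1/\varepsilon^3)}$, which is far from capacity.

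### 1.3 Results

Fix constants $\varepsilon\in(0,\frac12)$, $R\in(0,1-\varepsilon)$ and integers $\ell,L\ge1$. We consider four settings. The constant $c$ and the constant in $\Omega(\varepsilon^6)$ are absolute. Other implied constants may depend on the fixed parameters, but exponents of $\log k$ and $\log n$ in Theorems 2 and 3 do not.

| Setting | Alphabet | Rate at least | Radius | Input lists | Output list |
|---|---|---|---|---|---|
| A | $\mathbb F_{2^b}$, any fixed $b\ge c\log(2\ell)/\varepsilon$ | $1-\varepsilon$ | $\Omega(1)$ | $\ell$ | $O(1)$ |
| B | constant size | $R$ | $1-R-\varepsilon$ | $\ell$ | $O(1)$ |
| C | constant size | $R$ | $\frac{L}{L+1}(1-R-\varepsilon)$ | $1$ | $L$ |
| D | binary | $\Omega(\varepsilon^6)$ | $\frac12-\varepsilon$ | $1$ | $\lfloor 2/\varepsilon^2\rfloor$ |

In the theorems, messages are bit strings. Grouping message bits into constant-size symbols costs only a constant factor.

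**Theorem 1.** In each of the settings A–D there is an explicit infinite family of $\mathbb F_2$-linear locally list recoverable codes with query complexity and decoding time $2^{O(\sqrt{\log n\log\log n})}$. They can be encoded in time $n\cdot2^{O(\sqrt{\log n\log\log n})}$.

Settings A and B improve Theorems 5.5, 5.6, 6.1 and 6.2 of [HRW17]. They also improve the subpolynomial-query result of [KRSW18] in both query complexity and list size. Setting C approaches the generalized Singleton bound $\frac{L}{L+1}(1-R)$ [ST20], which limits even non-local list decoding. In particular, it gives list size $O(1/\varepsilon)$ at gap $\varepsilon$ from capacity.

Theorem 1 comes from a black-box reduction, so any better high-rate LDC will improve it.

**Theorem 2.** Fix $\tau>0$ and one of the settings A–D. Every sufficiently long binary LDC with rate $R_0$, radius $\tau$ and $Q_0$ queries yields a locally list recoverable code with the parameters of that setting, except that the rate is multiplied by $R_0$. It uses $O(Q_0\log n\,(\log\log n)^3)$ queries. Linearity is preserved, and encoding and decoding times grow by a factor $(\log n)^{O(1)}$.

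Theorem 2 follows from our main technical result.

**Theorem 3.** Fix $\eta\in(0,1)$ and one of the settings A–D. For every large $k$ there is an $\mathbb F_2$-linear code with $k$ message bits and an approximate decoder of accuracy $\eta$, with the parameters of that setting, that makes
$$O(\log k\,(\log\log k)^3)$$
queries. The decoder runs in time $(\log k)^{O(1)}$. Each codeword symbol can be computed deterministically in time $(\log k)^{O(1)}$ from oracle access to the message.

Setting D improves the rate, the query complexity and the list size of the constant-rate approximate codes of [DHIP26]. That paper also proves a logarithmic query lower bound for locally computable codes of constant rate. We make no claim about circuit depth, which it also studies, and our hidden constants are very large.

### 1.4 Method and credits

We write the message on a set with two partitions into *cells* of polylogarithmic size, and add a few check symbols to each cell. Each message symbol lies in only two cells, so the rate stays close to 1. List recovering a cell gives a constant number of candidates, and the task is to choose among them consistently.

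The partitions admit explicit random "thick paths". These are short sequences of layers of cells, in which every cell meets all cells of the previous layer at points that sample it well. We pass sets of surviving candidates along such a path. A closure argument confines all ambiguity to one small fixed set, so errors do not accumulate. The procedure needs only approximate, locally computable candidates, so the construction can be composed with itself.

Propagating from a random anchor along explicit random routes is the strategy of [DHIP26], who use direct product codes on high-dimensional expanders. High-rate list recovery of Tanner-type codes was studied in [HW15]. Our partitions are a variant of Margulis's expander, inspired by the complexes of [KO18], and Lemma 5 is a finite form of a standard argument for relative property (T) [Sha99]. Pre-encoding with an LDC is from [Tre03, HRW17]. Other borrowed ideas are credited where they are used.

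## 2. Two partitions

Let $q$ be a prime, $\mathbb F=\mathbb F_q$, $s\ge4$ and $\mathcal R=\mathbb F[z]/(z^s)$. The set of *points* is
$$P=\mathcal R^3\times\mathcal R^3,\qquad |P|=q^{6s}.$$
We write $u\in\mathcal R^3$ as $\sum_{i<s}u_iz^i$ with $u_i\in\mathbb F^3$.

Let $\mathcal M=\mathbb F^{3\times3}\times\mathbb F^3$. For $M=(A,c)\in\mathcal M$ define the *moves*
$$\Phi^0_M(u,w)=(u+Aw+c,\;w),\qquad \Phi^1_M(u,w)=(u,\;w+zAu+c).$$
For each *side* $\sigma\in\{0,1\}$, this is an action of the additive group $\mathcal M$ on $P$. Its orbits are the *cells* of side $\sigma$. Sides are always read modulo 2. Let $[p]_\sigma$ be the cell of side $\sigma$ containing $p$, and let $\Pi_\sigma f(p)$ be the average of $f$ over that cell.

A *random direction* is $M=(\mathbf a\mathbf b^{\mathsf T},\theta\mathbf a)$, where $\mathbf a,\mathbf b\in\mathbb F^3\setminus\{0\}$ and $\theta\in\mathbb F$ are uniform and independent.

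**Lemma 4 (lines sample cells).** Let $f:P\to[0,1]$. Let $y\in P$ be uniform and let $M$ be an independent random direction. Then
$$\mathbb E_{y,M}\Big(\mathbb E_{\mu\in\mathbb F}f(\Phi^\sigma_{\mu M}y)-\Pi_\sigma f(y)\Big)^2\le 2/q .$$

*Proof.* A nonzero linear functional on $\mathcal M$ takes the value $\mathbf a^{\mathsf T}(W\mathbf b+\theta\mathbf w)$ at $M$, for some $(W,\mathbf w)\ne0$. The vector $W\mathbf b+\theta\mathbf w$ is zero with probability at most $1/q$. If it is nonzero, it is orthogonal to $\mathbf a$ with probability at most $1/q$. So the functional vanishes at $M$ with probability at most $2/q$.

Write $y=\Phi^\sigma_Ny'$ with $y'\in P$ and $N\in\mathcal M$ uniform. Fix $y'$ and put $\varphi(N)=f(\Phi^\sigma_Ny')$, so that $\Pi_\sigma f(y)=\mathbb E\varphi$. Averaging $\varphi$ along the direction $M$ keeps exactly the Fourier coefficients whose functionals vanish at $M$. Parseval's identity gives the bound. ∎

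**Lemma 5 (expansion).** If $f:P\to[0,1]$ is constant on each cell of side $1-\sigma$, then
$$\mathbb E_y(\Pi_\sigma f(y)-\mathbb Ef)^2\le4q^{-3}.$$

*Proof.* Let $f_0,f_1$ have mean zero and be invariant under the moves of sides 0 and 1, respectively. We show
$$|\langle f_0,f_1\rangle|\le2q^{-3/2}\|f_0\|_2\|f_1\|_2. \tag{1}$$
Applying (1) to $f-\mathbb Ef$ and its orthogonal projection $\Pi_\sigma f-\mathbb Ef$ proves the lemma.

Index the characters of $P$ by pairs $\xi,\zeta\in(\mathbb F^3)^s$, using the pairing $\sum_i(\xi_i\cdot u_i+\zeta_i\cdot w_i)$. Put $\zeta_s=0$. Invariance has three consequences, for every matrix $A$:

- $|\hat f_0|$ is invariant under the substitution $\zeta_i\mapsto\zeta_i+A^{\mathsf T}\xi_i$ (for all $i$ simultaneously).
- $|\hat f_1|$ is invariant under the substitution $\xi_i\mapsto\xi_i+A^{\mathsf T}\zeta_{i+1}$.
- $\hat f_1(\xi,\zeta)=0$ unless $\zeta_0=0$.

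Let $o(\xi)$ be the least $i$ with $\xi_i\ne0$, and let $o(0)=\infty$. Partition the nonzero pairs into
$$Z_0=\{o(\xi)<o(\zeta)\},\qquad Z_1=\{\zeta\ne0,\ o(\zeta)\le o(\xi)\}.$$

Take $A$ uniform. The first substitution sends a given pair into $Z_0$ only if $\xi\neq0$ and $\zeta_i+A^{\mathsf T}\xi_i=0$ for $i=o(\xi)$. This has probability at most $q^{-3}$. The second sends a given pair with $\zeta_0=0$ into $Z_1$ only if $\zeta\ne0$ and $\xi_i+A^{\mathsf T}\zeta_{i+1}=0$ for $i=o(\zeta)-1$. This also has probability at most $q^{-3}$.

Averaging over $A$ gives $\sum_{Z_\sigma}|\hat f_\sigma|^2\le q^{-3}\|f_\sigma\|_2^2$ for both $\sigma$. Cauchy–Schwarz on $Z_0$ and on $Z_1$ now gives (1). ∎

**Lemma 6 (routes).** There are $t=\Theta(s)$ and a random sequence $M_0,\dots,M_t\in\mathcal M$ with the following properties, where $\Phi_j(\lambda)=\Phi^{\,j\bmod2}_{\lambda M_j}$.

1. Each $M_j$ is distributed as a random direction.
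2. $\Phi_j(\lambda)$ and $\Phi_{j+1}(\mu)$ commute, for all $j,\lambda,\mu$.
3. Given the sequence and any $y\in P$, one can compute $\lambda_1,\dots,\lambda_t\in\mathbb F$ such that $\Phi_t(\lambda_t)\cdots\Phi_1(\lambda_1)$ is the translation $p\mapsto p+y$.

Sampling the sequence and computing the $\lambda_j$ take time $\operatorname{poly}(s,\log q)$.

*Proof.* **The sequence.** Consider the graph on $[3]\times[3]\times\{0,1\}$ in which $(a,b,\epsilon)$ and $(a',b',\epsilon')$ are adjacent when $b\ne a'$ and $b'\ne a$. Any two vertices have a common neighbour, and the graph has loops. Hence it has a closed walk of some even length $h$ that visits every vertex at both an even and an odd time. Fix one and repeat it periodically, obtaining $(a_j,b_j,\epsilon_j)_{j\ge0}$. Put $t=36hs$.

Choose $G_0,G_1\in GL_3(\mathbb F)$ and $\theta\in\mathbb F$ uniformly and independently. Let $e_1,e_2,e_3$ be the standard basis. Reading the subscripts of $G$ modulo 2, set
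$$\mathbf a_j=G_je_{a_j},\qquad\mathbf b_j=G_{j+1}^{-\mathsf T}e_{b_j},\qquad M_j=(\mathbf a_j\mathbf b_j^{\mathsf T},(\theta+\epsilon_j)\mathbf a_j).$$
Property 1 is immediate.

If $i$ is even and $|i-j|=1$, then $\mathbf b_i\cdot\mathbf a_j=\mathbf b_j\cdot\mathbf a_i=0$. The move $\Phi_i(\lambda)$ adds to $u$ a multiple of $\mathbf a_i$ determined by $\mathbf b_i\cdot w$. The move $\Phi_j(\mu)$ adds to $w$ a multiple of $\mathbf a_j$ determined by $\mathbf b_j\cdot u$. Neither changes the quantity that the other reads. This proves property 2.

In any $h$ consecutive steps, the $M_j$ of a given parity include $(\mathbf a\mathbf b^{\mathsf T},\theta\mathbf a)$ and $(\mathbf a\mathbf b^{\mathsf T},(\theta+1)\mathbf a)$, with $\mathbf a$ and $\mathbf b$ each ranging over a basis. These span $\mathcal M$. Setting the scalars of the other parity to zero, we can therefore perform any one move in $h$ steps. It remains to write every translation as a product of $36s$ moves.

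**Translations.** Let $F=\Phi^0_{(I,0)}\Phi^1_{(I,0)}$, so that $F(u,w)=((1+z)u+w,\;zu+w)$. Its $2\times2$ matrix has determinant 1 and trace $2+z$. Hence $F+F^{-1}=2+z$.

Let $V=\mathbb F^3\times\mathbb F^3\subset P$ be the constants. The increasing chain of $\mathbb F$-subspaces $\sum_{i<j}F^iV$ stabilizes by $j=N:=6s$. Its limit is invariant under $F$, hence under $F^{-1}$, and hence under multiplication by $z$. So the limit is $P$.

Linear algebra now gives $c_0,\dots,c_{N-1}\in V$ with $y=\sum_{i<N}F^ic_i$. Writing $\tau_c$ for translation by $c$, we have
$$\tau_y=(\tau_{c_0}F)(\tau_{c_1}F)\cdots(\tau_{c_{N-1}}F)\,F^{-N}.$$
Each of $\tau_{c_i}$, $F$ and $F^{-1}$ is a product of two moves. The total is $6N=36s$. ∎

## 3. Gluing local lists

Suppose that every cell $v$, on both sides, has $L$ arbitrary *candidates* $f_{v,1},\dots,f_{v,L}:v\to\Sigma$. The *defect* of $x:P\to\Sigma$ is
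$$\operatorname{def}(x)=\sum_{v}\frac{|v|}{|P|}\min_a\operatorname{dist}(f_{v,a},x|_v),$$
where the sum is over the cells of both sides.

**Theorem 7.** Fix $L\geq1$ and $\eta\in(0,1)$, and put $\delta=\eta/(64L)$. There is a constant $K$ such that the following holds whenever $q\ge Ks$. There is an algorithm that takes a seed $\omega$, advice $a\in[K]$ and a point $p$, and outputs a symbol $x^{\omega,a}(p)$. It reads $O(s\log^2s)$ values of candidates and runs in time $\operatorname{poly}(s,\log q)$. For all candidates and every $x$ with $\operatorname{def}(x)\le\delta^2$,
$$\mathbb E_\omega\min_a\operatorname{dist}(x^{\omega,a},x)\le\eta .$$

### The algorithm

Take $t$ from Lemma 6. Choose a constant $m_0$ with
$$2(L+3)\,\delta^{-1}e^{-\delta^2m_0/2}\le\eta/8 .$$
Put $m_j=m_0+\lceil2\delta^{-2}\ln t\rceil$ for $0<j<t$, and $m_t=1$.

The seed has three independent parts: the sequence $(M_j)$, a uniform point $p_0$, and independent uniform scalars $\mu_{j,i}\in\mathbb F$ for $0\le j<t$ and $i\in[m_j]$. Set $\mu_{t,1}=0$.

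On input $p$, compute the $\lambda_j$ for the translation by $p-p_0$. Put $p_j=\Phi_j(\lambda_j)p_{j-1}$, so that $p_t=p$.

*Layer $j$* consists of the *nodes* $(j,i)$ for $i\in[m_j]$. Node $(j,i)$ has base point $y_{j,i}=\Phi_j(\mu_{j,i})p_j$ and cell $[y_{j,i}]_{j+1}$. The *meeting point* of nodes $(j-1,i')$ and $(j,i)$ is
$$\Phi_{j-1}(\mu_{j-1,i'})\,y_{j,i}=\Phi_j(\mu_{j,i}+\lambda_j)\,y_{j-1,i'}. \tag{2}$$
The two expressions are equal by Lemma 6(2). The first shows that this point lies in the cell of $(j,i)$. The second shows that it lies in the cell of $(j-1,i')$.

Each node *retains* some of the candidates of its cell, as follows.

- In layer 0, the advice tells each node to retain one specified candidate, or none. There are $(L+1)^{m_0}$ advice strings.
- Let $f$ be a candidate at a node of layer $j\ge1$. A node of layer $j-1$ *objects* to $f$ if none of its retained candidates agrees with $f$ at the meeting point. The candidate $f$ is retained if and only if at most a $6\delta$ fraction of layer $j-1$ objects.

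The cell of the last node contains $p$. Output the value at $p$ of its first retained candidate, or a default symbol if there is none.

The algorithm reads at most $2L\sum_jm_{j-1}m_j+1=O(s\log^2s)$ values.

### Proof of Theorem 7

**Step 1: three fixed sets.** Fix $x$. The sets in this step do not depend on the seed or on $p$.

Let $\Delta_{v,a}=\{p\in v:f_{v,a}(p)\ne x(p)\}$. Let $f_v^*$ be a candidate closest to $x|_v$. Let $E$ be the union, over all cells, of the sets where $f_v^*$ differs from $x$. Then $|E|\le\delta^2|P|$.

Call a cell $v$ *good* if $|E\cap v|\le\delta|v|$, and *bad* otherwise. Let $B_\sigma$ be the union of the bad cells of side $\sigma$. Then $|B_\sigma|\le\delta|P|$.

Build a set $U$ starting from $U=\emptyset$. While some pair $(v,a)$ has $0<|\Delta_{v,a}\setminus U|\le8\delta|v|$, add $\Delta_{v,a}$ to $U$. Each pair is used at most once, so
$$|U|\le8\delta L\sum_v|v|=16\delta L|P|=\eta|P|/4 .$$
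At the end, every pair $(v,a)$ satisfies
$$\Delta_{v,a}\subseteq U\quad\text{or}\quad|\Delta_{v,a}\setminus U|>8\delta|v|. \tag{3}$$

Use the advice that retains $f_v^*$ at each node of layer 0 whose cell $v$ is good, and nothing at the other nodes. Layer 0 is determined by the seed, so this advice does not depend on $p$. It therefore suffices to bound the error probability for a random seed and an independent uniform $p$.

**Step 2: most nodes sample well.** Consider a node of layer $j\ge1$. Its cell $v$ has side $\sigma=j-1$. Call the node *typical* if both of the following hold.

- The set $B_{1-\sigma}$ has density at most $2\delta$ in $v$.
- For each of the $L+2$ sets $E$, $B_{1-\sigma}$ and $\Delta_{v,a}\setminus U$ ($a\in[L]$), the fraction of the node's $m_{j-1}$ meeting points with layer $j-1$ that lie in the set is within $\delta$ of the set's density in $v$. Points are counted with multiplicity.

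All nodes of layer 0 count as typical.

The points $p_0$ and $p-p_0$ are independent and uniform. Condition on $p-p_0$, on all directions and on all the scalars $\mu$. The node's base point $y$ is then the image of $p_0$ under a fixed permutation of $P$. So $y$ is uniform and independent of the directions and scalars. By (2), the meeting points are $\Phi^\sigma_{\mu M_{j-1}}y$ for $m_{j-1}$ independent uniform values of $\mu$.

Apply Lemma 4 to the indicators of $E$, of $B_{1-\sigma}$, and of each set $\bigcup_{v'}(\Delta_{v',a}\setminus U)$, where $v'$ ranges over the cells of side $\sigma$. For each of these sets, the line average differs from the cell average by more than $\delta/2$ with probability at most $8/(q\delta^2)$. By Hoeffding's inequality, the sample average differs from the line average by more than $\delta/2$ with probability at most $2e^{-\delta^2m_{j-1}/2}$. By Lemma 5, the first condition fails with probability at most $4/(q^3\delta^2)$. So the node is atypical with probability at most
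$$\pi_j=(L+3)\Big(\frac8{q\delta^2}+2e^{-\delta^2m_{j-1}/2}\Big).$$

Let $\mathcal G$ be the event that in every layer at most a $\delta$ fraction of the nodes are atypical. By Markov's inequality,
$$\Pr[\neg\mathcal G]\le\sum_{j=1}^t\frac{\pi_j}\delta\le\frac{8t(L+3)}{q\delta^3}+\frac\eta8+\frac\eta8\le\frac\eta2,$$
provided $K$ is large enough. We also take $K\ge(L+1)^{m_0}$.

**Step 3: the invariant.** Assume $\mathcal G$. We claim that every typical node, with cell $v$, satisfies:

(i) each retained candidate agrees with $x$ on $v\setminus U$;

(ii) if $v$ is good, then $f_v^*$ is retained.

In layer 0, (ii) holds by the choice of advice. For (i), note that on a good cell $f_v^*$ has at most $\delta|v|$ errors, so they lie in $U$ by (3).

Assume the claim for layer $j-1$, and take a typical node of layer $j$.

For (i), suppose $\Delta_{v,a}\not\subseteq U$. By (3) and typicality, more than a $7\delta$ fraction of the nodes of layer $j-1$ have their meeting point in $\Delta_{v,a}\setminus U$. After removing the atypical ones, more than a $6\delta$ fraction of the layer remains. At each remaining node, all retained candidates agree with $x$ at the meeting point, while $f_{v,a}$ does not. All these nodes object, so $f_{v,a}$ is not retained.

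For (ii), suppose $v$ is good. By the induction hypothesis, a node of layer $j-1$ can object to $f_v^*$ only in one of three cases:

- It is atypical. This covers at most a $\delta$ fraction of the layer.
- Its cell is bad, so the meeting point lies in $B_{1-\sigma}$. This covers at most a $3\delta$ fraction.
- The meeting point lies in $E$. This covers at most a $2\delta$ fraction.

The total is at most $6\delta$, so $f_v^*$ is retained. This proves the claim.

Under $\mathcal G$, the single node of layer $t$ is typical. If also $p\notin U\cup B_{t+1}$, then by (ii) it retains a candidate, and by (i) the output is $x(p)$. The error probability is at most $\eta/2+\eta/4+\delta\le\eta$. ∎

## 4. Codes of rate close to one

A code is *systematic* if the message is a prefix of the codeword. Let $Q,T$ be eventually nondecreasing functions.

A *$(Q,T)$-scheme* consists of a constant $c$ and the following data. For all $\ell\geq1$, all $\varepsilon,\eta\in(0,1)$ and every field $\Sigma=\mathbb F_{2^b}$ with $b\ge c\log(2\ell)/\varepsilon$, there are constants $\alpha>0$ and $L$, and for every large $k$ there is a systematic linear code $\Sigma^k\to\Sigma^n$ such that:

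- $n\le(1+\varepsilon)k$ (we call $\varepsilon$ the *redundancy*);
- the code has an $(\alpha,\ell,L,\eta)$-approximate decoder making $O(Q(k))$ queries;
- given $k$, running the decoder takes time $O(T(k))$, as does deterministically computing one codeword symbol.

The scheme is *strong* if $\alpha$ is independent of $\eta$ and $L\le L_0\log(2/\eta)$, with $L_0$ independent of $\eta$. We need this property because the defect allowed in Theorem 7 shrinks as the list size grows.

**Lemma 8.** There is a strong $(k,2^{k^3})$-scheme.

*Proof.* This is the usual random coding argument. Take $c=9$, $\alpha=\varepsilon/9$ and $n=\lfloor(1+\varepsilon)k\rfloor$. Then $k\le(1-\varepsilon/3)n$ for large $k$. A uniform word lies within distance $\alpha$ of a fixed $S$ with probability at most
$$(2\ell)^n|\Sigma|^{-(1-\alpha)n}\le|\Sigma|^{-k}2^{-n}.$$
A random linear map sends linearly independent messages to independent uniform words, and there are at most $2^{|\Sigma|n}$ choices of $S$. So, with probability at least $1-2^{-n}$, no $S$ is within distance $\alpha$ of the encodings of $|\Sigma|+1$ linearly independent messages. The map is also injective with probability $1-o(1)$.

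Such a code has list size at most $|\Sigma|^{|\Sigma|}$. Find one by exhaustive search in time $2^{O(k^2)}$. Make it systematic by permuting coordinates and changing basis. Decode exactly by brute force. ∎

We use the following standard samplers.

**Fact 9.** For every $\delta>0$ there is $d_0(\delta)$ with the following property. For every fixed multiple $d$ of $d_0(\delta)$ and every perfect square $n$, there is a $d$-regular bipartite multigraph on $n+n$ vertices whose edges can be followed in either direction in time $(\log n)^{O(1)}$. For every $[0,1]$-valued function on the right vertices, all but $\delta n$ left vertices have a neighbourhood average within $\delta$ of the global average.

This follows from Chebyshev's inequality applied to a power of the 8-regular Margulis–Gabber–Galil graph, whose nontrivial eigenvalues are at most $5\sqrt2$ in absolute value [HLW06, Theorem 8.2]. Repeating edges gives multiples of the degree.

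The next lemma uses the construction of [AEL95] as an approximate LDC; compare [MMO23].

**Lemma 10.** A $(Q,T)$-scheme yields a strong $\big(Q(2k),\,T(2k)(\log k)^{O(1)}\big)$-scheme.

*Proof.* Fix $\ell,\varepsilon,\Sigma$. By the Gilbert–Varshamov bound there is $\rho>0$ such that systematic linear codes $\Sigma^j\to\Sigma^{j'}$ of relative distance at least $\rho$ exist whenever $j$ is large and $1+\varepsilon/20\le j'/j\le1+\varepsilon/10$.

Given $\eta$, put $\delta=\min(\eta/4,\rho/8)$. Take a large constant multiple $d$ of $d_0(\delta)$, and two such codes $E_1:\Sigma^\kappa\to\Sigma^d$ and $E_2:\Sigma^d\to\Sigma^{d'}$. Use the graph of Fact 9, with $n$ the least square that is at least $k/\kappa$.

Pad $x$ with zeros and split it into $n$ blocks of length $\kappa$, one for each left vertex. Encode each block by $E_1$ and place the result on the edges of its vertex. At each right vertex, encode the $d$ incident symbols by $E_2$. After ordering the coordinates suitably, this is a systematic linear code $\mathsf E$. For large $k$ its length is at most $(1+\varepsilon/3)k$.

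Suppose a word is within distance $\rho^2/8$ of $\mathsf E(x)$. Decode to a nearest codeword at each right vertex, and then at each left vertex. At most a $\rho/4$ fraction of the right vertices decode incorrectly. So all but $\delta n$ left vertices see at most a $\rho/4+\delta<\rho/2$ fraction of wrong symbols, and these decode correctly. The result is within distance $2\delta\le\eta/2$ of $x$. Each of its symbols needs $O(1)$ queries.

Now encode $\mathsf E(x)$ by the given scheme, with redundancy $\varepsilon/3$ and accuracy $\rho^2/16$. The total length is at most $(1+\varepsilon)k$. The radius and list size of this scheme do not depend on $\eta$. By Markov's inequality, each seed gives a candidate within distance $\rho^2/8$ of $\mathsf E(x)$ with probability at least $1/2$.

Take the candidates from $\lceil\log(2/\eta)\rceil$ independent seeds, and apply the decoder for $\mathsf E$ to each. The expected distance from $x$ to the best output is at most $\eta/2+\eta/2$. ∎

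**Lemma 11.** A strong $(Q,T)$-scheme yields a scheme with query bound $\log k\cdot\log\log k\cdot Q(\log^{50}k)$ and time bound $(\log k)^{O(1)}\,T(\log^{50}k)$.

*Proof.* **Constants.** Fix $\ell,\varepsilon,\Sigma,\eta$. We use the strong scheme with redundancy $\varepsilon/4$ and accuracy $\beta$. Let $\alpha'$ be its radius and $L'\le L_0\log(2/\beta)$ its list size. Put $\delta=\eta/(128L')$. Since $\beta\log^2(2/\beta)\to0$ as $\beta\to0$, we can fix $\beta$ with $12\beta\le\eta\delta^2$. Set $\alpha=\alpha'\beta/2$.

**Size of $P$.** Let $s=\lfloor\log k/(18\log\log k)\rfloor$ and $Y=k^{1/(6s)}$. For large $k$ we have $\log^3k\le Y\le\log^4k$. Let $q$ be the least prime that is at least $Y$. By Ingham's theorem [Ing37], $q\le Y+Y^{2/3}$ for large $Y$. Hence
$$k\le|P|=q^{6s}\le k\,e^{6s/\log k}\le2k .$$
Also $q/s\to\infty$, and $D:=q^{12}\le\log^{50}k$. Identify $[k]$ with a subset of $P$ using base-$q$ digits, and extend messages to $P$ by zeros.

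**Indexing cells.** On a cell of side 0, $w$ is constant. Call the cell *regular* if the coefficient vectors $w_1,w_2,w_3$ are linearly independent. The move $(A,c)$ adds $(Aw_0+c,Aw_1,Aw_2,Aw_3)$ to $(u_0,u_1,u_2,u_3)$. So these twelve coordinates identify a regular cell with $\mathbb F^{12}$.

Likewise, a cell of side 1 is *regular* if $u_0,u_1,u_2$ are independent. A move adds $(c,Au_0,Au_1,Au_2)$ to $(w_0,w_1,w_2,w_3)$, and these coordinates identify the cell with $\mathbb F^{12}$.

Name a regular cell by the other $6s-12$ coordinates of its unique point whose twelve distinguished coordinates are zero. There are $|P|/D$ possible names on each side. Converting between points and (name, position) pairs is linear algebra. On each side, the irregular cells cover at most a $q^{-1}+q^{-2}+q^{-3}\le2/q$ fraction of $P$.

**The code.** Let $C'$ be the code of the strong scheme with message length $D$. The codeword of $x$ consists of $x$, followed by one slot for each side and each possible name. The slot of a regular cell $v$ holds the check symbols of $C'(x|_v)$. Unused slots hold zeros. The length is at most
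$$k+2\cdot\frac{|P|}D\cdot\frac{\varepsilon D}4\le(1+\varepsilon)k .$$

**The decoder.** Let $S$ be within distance $\alpha$ of this codeword. It supplies lists for each $C'(x|_v)$, where padding positions get the list $\{0\}$. Choose one seed $\omega'$ for the decoder of $C'$ and use it on all regular cells. This defines candidates $f_{v,a}$ for $a\in[L']$. Each value of a candidate costs $O(Q(D))$ queries. Give the irregular cells all-zero candidates.

At most $2\alpha|P|$ lists are wrong, and the inner codewords of one side occupy disjoint positions. So on each side, the regular cells whose inner codeword is farther than $\alpha'$ from its lists cover at most a $2\alpha/\alpha'=\beta$ fraction of $P$. On every other regular cell, the best candidate has expected error at most $\beta$. Thus
$$\mathbb E_{\omega'}\operatorname{def}(x)\le2(\beta+\beta+2/q)\le6\beta .$$
By Markov's inequality, $\operatorname{def}(x)\le\delta^2$ except with probability $\eta/2$.

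Apply Theorem 7 with list size $L'$, accuracy $\eta/2$ and an independent seed. The resulting decoder has accuracy $\eta$ and constant list size. It reads $O(s\log^2s)=O(\log k\log\log k)$ values of candidates. The time bounds follow from the explicit indexing above. ∎

**Proposition 12.** There is a strong $\big(\log k\,(\log\log k)^3,\ (\log k)^{O(1)}\big)$-scheme.

*Proof.* Start from Lemma 8, and apply Lemma 11 followed by Lemma 10 three times. Put $k_0=k$ and $k_{i+1}=\log^{50}(2k_i)$, so that $k_3=(\log\log\log k)^{O(1)}$. The query bound is
$$O\Big(k_3\prod_{i=0}^2\log k_i\,\log\log k_i\Big)=\log k\,(\log\log k)^2(\log\log\log k)^{O(1)} .$$
The time bound is $(\log k)^{O(1)}2^{k_3^3}=(\log k)^{O(1)}$. Each of the six applications multiplies $c$ by at most 4. ∎

## 5. Capacity and list size

We now apply the distance amplification of [AEL95] and then prune the list. The inner code has the subspace design property studied in [GK16]. In this section, dimensions and affine spans are over $\mathbb F_2$.

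**Lemma 13.** Let $h\ge1$, $\gamma>0$ and $\Sigma=\mathbb F_{2^b}$ with $b\ge(h+2)/\gamma$. For all $1\le\kappa\le d$ there is an $\mathbb F_2$-linear map $I:\Sigma^\kappa\to\Sigma^d$ such that every subspace $W\subseteq\Sigma^\kappa$ of dimension at most $h$ satisfies
$$\mathbb E_{i\in[d]}\dim W_i\le(\kappa/d+\gamma)\dim W,\qquad\text{where } W_i=\{w\in W:I(w)_i=0\}.$$

*Proof.* Choose $I$ uniformly. For $1\le j\le h$, there are at most $2^{jb\kappa+j^2d}$ ways to choose a $j$-dimensional $W$ and subspaces $V_1,\dots,V_d\subseteq W$. The probability that $V_i\subseteq W_i$ for all $i$ is $2^{-b\sum_i\dim V_i}$. So a violation in dimension $j$ has probability at most $2^{jd(j-b\gamma)}\le4^{-j}$. These probabilities sum to less than 1. ∎

### 5.1 The code, and setting B

Given $R,\varepsilon,\ell,L,\eta$, choose constants in the following order.

1. Put $\gamma=\varepsilon/10$ and $h=\max(L,\lceil\ell/\gamma\rceil)$.
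2. Take $\Sigma$ large enough for Lemma 13, and for Proposition 12 with input list size $2^h$ and redundancy $\gamma$. Let $\alpha_1$ be the resulting radius. It does not depend on the accuracy.
3. Put $\delta=\min\{\gamma,\ \alpha_1/2,\ \eta/(20(L+1)^{L+1})\}$.
4. Take a multiple $d\ge1/\gamma$ of $d_0(\delta)$, and put $\kappa=\lceil(R+2\gamma)d\rceil$. Lemma 13 gives a map $I$ with
$$\mathbb E_i\dim W_i\le(R+4\gamma)\dim W\qquad(\dim W\le h). \tag{4}$$
In particular, $I$ is injective.
5. Put $\eta_1=\eta^2\gamma/(32\kappa d)$.

Let $k$ be a large multiple of $\kappa$. Let $C_1:\Sigma^k\to\Sigma^{n_1}$ be the code of Proposition 12 with accuracy $\eta_1$. Use the graph of Fact 9, with $n$ the least square that is at least $n_1/\kappa$. Then
$$k\le n\kappa\le(1+\gamma+o(1))k\le2k .$$

Pad $C_1(x)$ with zeros and split it into $n$ blocks of length $\kappa$, one for each left vertex. Encode each block by $I$ and place the result on the edges of its vertex. The symbol of $C(x)$ at a right vertex is the tuple of its $d$ edge symbols. Thus $C$ has alphabet $\Gamma=\Sigma^d$. Its rate is at least $(R+2\gamma)/(1+\gamma)-o(1)$, which exceeds $R$.

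We first bound the inner list size. Given $d$ lists of size at most $\ell$, consider the blocks whose $I$-encodings agree with the lists on at least an $R+8\gamma$ fraction of coordinates. Suppose $h+1$ of them are affinely independent, and let $W$ be the span of their differences. At coordinate $i$, group those that agree with the list according to their symbol. There are at most $\ell$ groups, and the differences from one representative of each group are independent elements of $W_i$. So at most $\ell+\dim W_i$ of them agree at $i$. By (4),
$$(h+1)(R+8\gamma)\le\ell+h(R+4\gamma),$$
which contradicts $h\ge\ell/\gamma$. Hence there are at most $2^h$ such blocks.

Now suppose $\operatorname{dist}(C(x),S)\le1-R-\varepsilon$. Project the lists $S$ to the edges. By Fact 9, all but $\delta n$ left vertices see agreement at least $R+10\gamma-\delta\ge R+8\gamma$. Brute-force list recovery at the left vertices therefore gives lists of size at most $2^h$ for the symbols of $C_1(x)$. Each list costs $d$ queries, and at most $\delta n\kappa\le\alpha_1n_1$ of them are wrong.

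Running the decoder of $C_1$ on these lists gives a $(1-R-\varepsilon,\ell,O(1),\eta_1)$-approximate decoder for $C$. This is setting B.

### 5.2 Pruning

Since $C_1$ is systematic, its first $k/\kappa$ blocks are blocks of the message. Call the corresponding left vertices *message vertices*. A *completion* of $y\in\Sigma^k$ is a word in $\Gamma^n$ that agrees with $C(y)$ on every edge at a message vertex. Call two messages *far* if their distance is at least $\eta/8$. Write $(a)_+=\max(a,0)$.

The next lemma combines the partition argument of Chen and Zhang [CZ25] with the local-to-global principle of Jeronimo, Mittal, Srivastava and Tulsiani [JMST25].

**Lemma 14.** Let $H$ be a nonempty set of at most $L+1$ pairwise far messages, with a completion $c_y$ of each $y\in H$. Let $g\in\Gamma^n$. For each right vertex $r$ put $e_r=\{y\in H:c_y(r)=g(r)\}$. Then
$$\mathbb E_r(|e_r|-1)_+\le(|H|-1)(R+5\gamma).$$

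*Proof.* Use induction on $|H|$. The case $|H|=1$ is trivial.

For a partition $\mathcal P$ of $H$ into at least two parts, let $N_{\mathcal P}(r)$ be the number of parts that meet $e_r$. Put
$$\phi_{\mathcal P}(r)=\frac{(N_{\mathcal P}(r)-1)_+}{|\mathcal P|-1}\in[0,1].$$
At most $(L+1)^{L+1}\delta n\le\eta n/20$ left vertices fail to sample some $\phi_{\mathcal P}$ to within $\delta$. Two far messages differ at no fewer than $\eta k/(8\kappa)\ge\eta n/16$ message vertices. So some message vertex $v$ samples every $\phi_{\mathcal P}$ to within $\delta$, and the blocks of $H$ at $v$ are not all equal.

Among these blocks choose an affine basis $w_0,\dots,w_j$ of their affine span, where $1\le j\le L$. Let $W$ be the span of their differences. Put $y\in H$ in the part $H_i$ if $i$ is the least index such that the block of $y$ lies in the affine span of $w_0,\dots,w_i$. This is a partition $\mathcal P$ into $j+1$ nonempty parts, and blocks chosen from distinct parts are affinely independent.

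If the $i$-th edge of $v$ leads to $r$, all members of $e_r$ put the same symbol on that edge. Hence $(N_{\mathcal P}(r)-1)_+\le\dim W_i$. By (4) and the choice of $v$,
$$\mathbb E_r(N_{\mathcal P}(r)-1)_+\le j(R+5\gamma).$$
Finally,
$$(|e_r|-1)_+=(N_{\mathcal P}(r)-1)_++\sum_{i=0}^j(|e_r\cap H_i|-1)_+ .$$
Apply the induction hypothesis to each $H_i$, and use $j+\sum_i(|H_i|-1)=|H|-1$. ∎

Let $J$ be either the identity on $\Gamma$ or a fixed binary encoding of $\Gamma$, applied to each symbol. Given a received word $g$ for $J\circ C$, define the *score* of a message $y$ as the largest relative agreement of $g$ with $J(c)$, over all completions $c$ of $y$.

**Lemma 15.** Suppose $J\circ C$ has an $(\alpha,1,O(1),\eta_1)$-approximate decoder. Suppose also that, for every $g$, at most $L$ pairwise far messages can have score greater than $1-\alpha-2\gamma$. Then $J\circ C$ has an $(\alpha,1,L,\eta)$-approximate decoder. It uses $O(1)$ calls to the given decoder and $O(1)$ further queries.

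*Proof.* The best completion can be chosen separately at each right vertex. So the score is an average of $n$ terms in $[0,1]$. Each term depends on $O(1)$ symbols of $y$ and $g$, and each symbol of $y$ affects at most $d$ terms.

Add $O(1)$ random sample positions to the seed. Use them to estimate the scores of all candidates to within $\gamma/2$, and their pairwise distances to within $\eta/8$, with total failure probability at most $\eta/4$. Discard the candidates with estimated score below $1-\alpha-\gamma$. From the rest, greedily select a maximal set whose estimated pairwise distances are at least $\eta/4$. Output the first $L$ selected candidates, padding the list arbitrarily if there are fewer. The selection depends only on the seed and $g$, so it can be recomputed in each call.

Let the encoding of $x$ be within distance $\alpha$ of $g$. Then $x$ has score at least $1-\alpha$. Except with probability $\eta/4$, some candidate $x'$ satisfies
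$$\operatorname{dist}(x',x)\le4\eta_1/\eta=\eta\gamma/(8\kappa d).$$
Its score is then at least $1-\alpha-\gamma/8$.

Suppose also that all estimates are accurate. Then $x'$ is not discarded. The selected candidates are pairwise far and have score greater than $1-\alpha-2\gamma$, so there are at most $L$ of them. By maximality, one is within distance $3\eta/8$ of $x'$, and hence within $\eta/2$ of $x$. The expected error is at most $\eta/2+\eta/4+\eta/4$. ∎

### 5.3 Settings C and D

**Setting C.** Take $\ell=1$, let $J$ be the identity, and put $\alpha=\frac L{L+1}(1-R-\varepsilon)$. Section 5.1 supplies the decoder required by Lemma 15. By Lemma 14, the scores of any $L+1$ pairwise far messages sum to at most $1+L(R+5\gamma)$. So one of the scores is at most
$$\frac{1+L(R+5\gamma)}{L+1}=1-\alpha-\frac{5\gamma L}{L+1}<1-\alpha-2\gamma .$$
Lemma 15 applies.

**Setting D.** Identify bits with $\pm1$, and call the normalized inner product the *correlation*. We use the following Johnson bound. If $m$ words have pairwise correlations at most $\varepsilon^2/2$, and each has correlation at least $\varepsilon$ with a word $g$, then $m\le2/\varepsilon^2$. Indeed, Cauchy–Schwarz applied to their sum gives $m^2\varepsilon^2\le m+m^2\varepsilon^2/2$.

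Run Section 5.1 with both its rate parameter and its gap parameter equal to $\varepsilon^2/8$, and with $\ell=L=\lfloor2/\varepsilon^2\rfloor$. Thus $\gamma=\varepsilon^2/80$. Let $J$ be a binary linear code of rate $\Omega(\varepsilon^4)$ whose distinct codewords have correlation at most $\varepsilon^2/4$. It exists by the Gilbert–Varshamov bound. The code $J\circ C$ has rate $\Omega(\varepsilon^6)$.

Suppose $g$ is within distance $\alpha=\frac12-\varepsilon$ of $J(C(x))$, so their correlation is at least $2\varepsilon$. Then at least an $\varepsilon$ fraction of the blocks have correlation at least $\varepsilon$. For each block, list the symbols whose $J$-encoding has correlation at least $\varepsilon$ with it. By the Johnson bound there are at most $\ell$ of them. These lists are within distance $1-\varepsilon\le1-\varepsilon^2/4$ of $C(x)$. So Section 5.1 gives the decoder required by Lemma 15.

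Apply Lemma 14 with $|H|=2$ and with one of the two completions as the received word. It shows that completions of two far messages coincide on at most an $\varepsilon^2/4$ fraction of the right vertices. Their $J$-encodings therefore have correlation at most $\varepsilon^2/2$. A score above $1-\alpha-2\gamma$ means correlation at least $\varepsilon$ with $g$. By the Johnson bound, at most $L$ pairwise far messages have such a score. Lemma 15 applies.

## 6. Proofs of the main theorems

**Proof of Theorem 3.** Proposition 12 gives setting A, and Section 5 gives settings B, C and D, with messages over a constant-size field $\mathbb F_{2^b}$. For a message of $k$ bits, add $O(1)$ zero bits and group the bits into field symbols. This at most doubles the relative error, so we start with accuracy $\eta/2$. It changes the rate by $o(1)$, which the slack in our rate bounds absorbs. All steps after Proposition 12 cost a constant factor in queries and a polylogarithmic factor in time. ∎

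**Proof of Theorem 2.** Let $C_0$ be the LDC, and let $C$ be the code of Theorem 3 with accuracy $\tau/3$. Encode $x$ as $C(C_0(x))$. The preprocessing step chooses the seed $\omega$. The algorithm $A_a$ runs the local decoder of $C_0$, answering its queries with the approximate decoder on seed $\omega$ and index $a$.

Suppose the codeword is within the stated radius of $S$. By Markov's inequality, with probability at least $2/3$ over $\omega$, some index $a$ defines a fixed word within distance $\tau$ of $C_0(x)$. For that $a$ and every $i$, we have $A_a(i)=x_i$ with probability at least $2/3$. Rates multiply, and so do query complexities. ∎

Using a smaller constant accuracy makes the success probability of the preprocessing any constant below 1.

**Proof of Theorem 1.** We use the LDCs of [KMRS17], in the form stated in [HRW17, Theorem 5.8], with symbols written in binary. For every $R_0<1$ there are $\tau>0$ and an explicit infinite family of binary linear LDCs of rate at least $R_0$ and radius $\tau$. Their query complexity and decoding time are $2^{O(\sqrt{\log n\log\log n})}$, and their encoding time is $n\cdot2^{O(\sqrt{\log n\log\log n})}$.

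Apply Theorem 2 with $R_0$ close enough to 1. In setting A, use $\varepsilon/2$ in place of $\varepsilon$. In settings B and C, use $(R+\varepsilon/2,\varepsilon/2)$ in place of $(R,\varepsilon)$, which leaves the radius unchanged. Setting D needs no adjustment. The polylogarithmic overhead is absorbed into $2^{O(\sqrt{\log n\log\log n})}$. ∎
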